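\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
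\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Multifractal eigenvectors of sparse Gaussian networks]{Multifractality and large deviations for the eigenvectors of Gaussian networks with constant average degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Gaussian network is an Erd\H{o}s-R\'enyi graph $\cG_{n,d/n}$ with i.i.d.\ Gaussian weights on its edges. For fixed $d$, Ganguly and Nam found the large deviations of the largest eigenvalue and described the corresponding eigenvector. For the bulk of the spectrum, Cugliandolo, Schehr, Tarzia and Venturelli predicted that the eigenvectors are extended but multifractal. We prove this prediction and compute the exponents. The results hold at every energy satisfying the resonant delocalization criterion, which for large $d$ includes all $0<|E|\le c_0d$. They involve a single number $\kappa\in(0,\frac12)$, defined through a product of i.i.d.\ $2\times2$ matrices.
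\begin{enumerate}
\item (Multifractal spectrum): Almost every individual eigenvector $\psi$ of the giant component near such an energy satisfies
$$\sum_x|\psi(x)|^{2q}=n^{-\min\{q-1,\,\frac{q\kappa}{1+\kappa}\}+o(1)},\qquad \|\psi\|_\infty^2=n^{-\frac{\kappa}{1+\kappa}+o(1)}.$$
\item (Large deviations): For $0<\alpha<1$, the mean number of entries with $\psi(x)^2\ge n^{-\alpha}$ is $n^{\alpha-\kappa(1-\alpha)+o(1)}$. This includes the range where such entries occur only in rare eigenvectors.
\end{enumerate}
In particular, complete delocalization fails by a power of $n$ however large $d$ is: the exponent of $\|\psi\|_\infty$ tends to $-\frac16$, and not to $-\frac12$, as $d\to\infty$. The proofs use a resolvent estimate at the scale of the eigenvalue spacing, obtained from the recurrence of a branching random walk on the hyperbolic plane.
\end{abstract}

\maketitle

{\small\tableofcontents}

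\section{Introduction}

How an eigenvector distributes its mass among the coordinates is one of the basic questions about a random matrix. For the Gaussian orthogonal ensemble, rotational invariance gives the answer: each eigenvector is uniform on the sphere, so no entry exceeds $n^{-1/2+o(1)}$. Such \emph{complete delocalization} is now known for Wigner matrices \cite{ESY}, for Erd\H{o}s-R\'enyi graphs whose average degree is at least a large multiple of $\log n$ \cite{HKM}, and for random regular graphs of fixed degree \cite{HY}. At the opposite extreme are the localized eigenvectors produced by strong disorder \cite{AM}, which are essentially carried by a bounded number of sites.

This article is about a third possibility. A unit vector $\psi\in\R^n$ is called \emph{multifractal} if
\begin{equation}\label{Dq}
\sum_x|\psi(x)|^{2q}=n^{-(q-1)D_q+o(1)}
\end{equation}
with dimensions $D_q$ that depend on $q$. Multifractality is central to the physics of the Anderson transition \cite{EM}, and whether it can occupy a whole phase on a sparse graph has been much debated \cite{DAKS,TMS}. Rigorous results are scarce. Eigenvectors of intermediate dimension occur in the Rosenzweig-Porter model \cite{vSW}, where they are fractal with a single dimension. We know of no earlier rigorous computation of a nontrivial multifractal spectrum in the delocalized phase of a random matrix ensemble.

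We consider Gaussian networks with constant average degree, a standard model of a sparse random matrix \cite{RB,FM}. The top of their spectrum is well understood. Ganguly and Nam \cite{GN} showed that $\lambda_1$ is asymptotic to $\sqrt{2\log n}$ and found the exact exponents of both its tails. They also proved that under a large upward deviation the leading eigenvector concentrates on a clique. Other weights and diverging degrees were treated in \cite{GHN,AuB}.

Much less is known inside the spectrum. On trees, the self-consistent theory of \cite{AAT} was made rigorous by Aizenman and Warzel \cite{AW}. Building on this, mobility edges were established for L\'evy matrices \cite{ABL} and for the Bethe lattice \cite{AL}. The latter result was transferred to random regular graphs in \cite{LL}, for eigenvectors averaged over a spectral window of fixed length. Quantum ergodicity \cite{AS} and, very recently, bulk universality \cite{OAI} hold on such graphs at weak diagonal disorder. For Erd\H{o}s-R\'enyi graphs, the local limit has some absolutely continuous spectrum when $d$ is a large constant \cite{ArB}, and individual eigenvectors have been described when $d$ is roughly logarithmic \cite{ADK1,ADK2}. None of these works determines the size of the entries of a bulk eigenvector of a Gaussian network.

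Our starting point is a prediction of Cugliandolo, Schehr, Tarzia and Venturelli \cite{CSTV} for exactly this model. By solving the cavity equations numerically, they found a region of parameters in which the dimensions \eqref{Dq}, computed from averaged moments, are
\begin{equation}\label{pred}
D_q=\min\Big\{1,\frac{\beta-1}{q-1}\Big\}\qquad (q>1)
\end{equation}
for some $\beta>1$. They attributed the effect to pieces of the graph which are only weakly attached to the rest. We prove \eqref{pred} and identify $\beta$. We also find the dimensions of individual eigenvectors, which turn out to be different.

\subsection{Setup and main results:}
Fix $d>1$. Let $X$ be the adjacency matrix of $\cG_{n,d/n}$, and let $Z_{xy}=X_{xy}Y_{xy}$, where $Y$ is symmetric with independent standard Gaussian entries on and above the diagonal. Let $\cC$ be the giant component; formally, $\cC$ is the union of the components with more than $\sqrt n$ vertices. The nonzero eigenvalues of $Z$ are almost surely simple (Lemma \ref{palm}). For a compact interval $I\not\ni0$, let $\cE(I)$ be the set of eigenpairs $(\lambda,\psi)$ with $\lambda\in I$, $\|\psi\|_2=1$ and $\psi$ supported in $\cC$, where $\pm\psi$ are identified.

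Both the phase and the exponent are defined through the matrices
\begin{equation}\label{Mdef}
M(a,w)=\begin{pmatrix}0&-1/w\\ w&a/w\end{pmatrix},\qquad\text{which act by}\quad g\mapsto-\frac1{a+w^2g}.
\end{equation}
Given an energy $E\ne0$ and a real random variable $V$, the \emph{chain with potential $V$} is the product $M^{(k)}=M_1\cdots M_k$ with $M_j=M(E+V_j,w_j)$. Here the $V_j$ are copies of $V$, the $w_j$ are standard Gaussians, and all of them are independent.

\smallskip\noindent\emph{The phase.} Let $\HH$ be the open upper half plane. For a probability measure $\mu$ on $\overline\HH$, put $\Sigma_\mu=\sum_{i=1}^Nw_i^2g_i$, where $N\sim\mathrm{Poisson}(d)$, $w_i\sim N(0,1)$ and $g_i\sim\mu$ are independent. For $z\in\overline\HH$ with $\Re z\ne0$, the cavity equation reads
\begin{equation}\label{rde}
\mu=\Phi_z\mu:=\text{the law of }-\frac1{z+\Sigma_\mu}.
\end{equation}
A solution is \emph{real} if it is supported on $\R$, which forces $z=E$ to be real. For a real solution, consider the chain with potential $\Sigma_\mu$ and set
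\begin{equation}\label{Lambda}
\Lambda(E,\mu)=d\lim_{k\to\infty}\big(\E\|M^{(k)}\|^{-1}\big)^{1/k}.
\end{equation}
By supermultiplicativity, the limit exists and is also the supremum. We define
$$\cD=\{E\ne0:\ \Lambda(E,\mu)>1\text{ for every real solution }\mu\text{ at }E\}.$$
This is a form of the delocalization criterion of \cite{AAT,FM,AW}. Proposition \ref{phase} below describes its scope.

\smallskip\noindent\emph{The exponent.} Let $\rho$ be the extinction probability of the Poisson$(d)$ Galton-Watson tree, and let $d_*=d\rho<1$. Let $\T_*$ be the Poisson$(d_*)$ Galton-Watson tree with root $v$ and standard Gaussian weights. It is finite, so its Green function $G(E)$ is well defined almost surely. Define $V_*$ by $G_{vv}(E)=-1/(E+V_*)$. For the chain with potential $V_*$, let
$$\Theta_E(p)=\lim_{k\to\infty}\big(\E\|M^{(k)}\|^{2p}\big)^{1/k},\qquad 0\le p<\tfrac12.$$
By Lemma \ref{exponent}, the equation
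\begin{equation}\label{kappa}
d_*\,\Theta_E(\kappa)=1
\end{equation}
has a unique root $\kappa=\kappa(E)\in(0,\frac12)$, and this root is continuous in $E\neq0$.

\smallskip
From now on, $I\subset\cD$ is a compact interval of positive length. We will see that $\E|\cE(I)|$ is of order $n$. A property holds for \emph{almost all} pairs in $\cE(I)$ if the expected number of exceptions is $o(n)$. We write $n^{a\pm\e}$ for a number between $n^{a-\e}$ and $n^{a+\e}$.

\begin{theorem}[Multifractal spectrum of individual eigenvectors]\label{main1}
Fix $\e>0$, $q>0$ and $\alpha\in(0,1)$. Almost all $(\lambda,\psi)\in\cE(I)$ satisfy, with $\kappa=\kappa(\lambda)$,
\begin{align}
\sum_x|\psi(x)|^{2q}&=n^{-\min\{q-1,\,\frac{q\kappa}{1+\kappa}\}\pm\e},\label{m1}\\
\|\psi\|_\infty^2&=n^{-\frac\kappa{1+\kappa}\pm\e},\label{m2}
\end{align}
and, whenever $\alpha-\kappa(1-\alpha)\ge\e$,
\begin{equation}\label{m3}
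\#\{x:\psi(x)^2\ge n^{-\alpha}\}=n^{\alpha-\kappa(1-\alpha)\pm\e}.
\end{equation}
\end{theorem}

\begin{remark}[Extended but multifractal]
Thus $D_q=1$ for $q\le1+\kappa$, after which $D_q$ decreases strictly to $\kappa/(1+\kappa)$. The eigenvectors are extended in a strong sense: all but an arbitrarily small part of their mass lies on entries of size $O(n^{-1/2})$; see \eqref{ergodic}. On top of this background, each of them has peaks at every polynomial scale up to \eqref{m2}.
\end{remark}

Still higher peaks occur in a polynomially small fraction of the eigenvectors. The next result gives their frequency.

\begin{theorem}[Large deviations and averaged moments]\label{main2}
Let $\kappa_I=\min_{E\in I}\kappa(E)$. For every $\alpha\in(0,1)$ and $q>0$,
\begin{align}
\frac1n\,\E\sum_{(\lambda,\psi)\in\cE(I)}\#\{x:\psi(x)^2\ge n^{-\alpha}\}&=n^{\alpha-\kappa_I(1-\alpha)+o(1)},\label{m4}\\
\frac1n\,\E\sum_{(\lambda,\psi)\in\cE(I)}\sum_x|\psi(x)|^{2q}&=n^{-\min\{q-1,\,\kappa_I\}+o(1)}.\label{m5}
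\end{align}
\end{theorem}

\begin{remark}[Comparison with the prediction]
Equation \eqref{m5} is \eqref{pred} with $\beta=1+\kappa$. Hence $1<\beta<\frac32$ for all parameters. For $q>\beta$, the exponents in \eqref{m1} and \eqref{m5} differ. The average is then dominated by about $n^{1-\kappa}$ eigenvectors which have an entry of size $n^{-o(1)}$, although their eigenvalues lie in the delocalized phase.
\end{remark}

The following proposition shows that the theorems cover a large part of the spectrum. It also shows that $\cD$ is the natural range for them: where the criterion fails strictly, the local limit satisfies the localization condition of Simon and Wolff \cite{SW}.

\begin{proposition}[Extent of the phase]\label{phase}\leavevmode
\begin{enumerate}
\item There are absolute constants $c_0,d_0>0$ such that $\{0<|E|\le c_0d\}\subset\cD$ for all $d\ge d_0$. Moreover, $\kappa(E)\to\frac12$ as $d\to\infty$, uniformly over $d^{-1}\le|E|\le d$.
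\item Let $A$ be the Poisson$(d)$ Galton-Watson tree with root $v$ and standard Gaussian weights. If $\Lambda(E,\mu)<1$ for some real solution $\mu$, then almost surely the equation $(A-E)\phi=\1_v$ has a square summable solution.
\end{enumerate}
\end{proposition}

For large $d$, almost all eigenvalues have size at most about $2\sqrt d$, well below $c_0d$. Combining the proposition with \eqref{m2} gives the following.

\begin{corollary}
For every $\e>0$ and every sufficiently large fixed $d$, almost all eigenvectors of the giant component with $d^{-1}\le|\lambda|\le c_0d$ satisfy
$$n^{-1/6}\le\|\psi\|_\infty\le n^{-1/6+\e}.$$
\end{corollary}

We do not treat the energy $0$, the critical energies at which $\min_\mu\Lambda(E,\mu)=1$, or negative $q$. The theorems hold for every $d>1$, but we verify that $\cD$ is nonempty only for large $d$.

\subsection{Organization of the article}
Section \ref{s:ideas} outlines the arguments. Section \ref{s:chain} collects the basic tools, studies the exponent $\kappa$, and constructs the trees responsible for large entries. Section \ref{s:deloc} proves delocalization at the optimal scale. The lower bounds are in Section \ref{s:lower}. Section \ref{s:upper} contains the upper bounds and completes the proofs of Theorems \ref{main1} and \ref{main2}. Two averaging lemmas and Proposition \ref{phase} are proved in the appendix.

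\section{Key ideas of the proofs}\label{s:ideas}

\noindent\textit{Where the large entries come from:} Finite trees distributed as $\T_*$ hang from the giant component. Along a path of length $k$ in such a tree, an eigenvector is propagated by the chain with potential $V_*$. There are $d_*^k$ such paths on average, so \eqref{kappa} says that a path with $\|M^{(k)}\|^2\approx t$ occurs with probability $t^{-\kappa}$. This is the mechanism behind Kesten's power laws \cite{Kes}. With further probability $t^{-1}$, the far end of the path resonates with $E$, and then $\psi^2$ is amplified by a factor $t$. We call such a tree a \emph{trap}. Taking $t=n^{1-\alpha}$ suggests $n\,t^{-1-\kappa}$ entries with $\psi(x)^2\approx n^{-\alpha}$, as in \eqref{m3}.

\medskip\noindent\textit{Lower bound:} The difficulty is that the eigenvalue depends on the traps. We remove this dependence by a change of variables in the norm of one row, in the spirit of \cite{KS}. It replaces the eigenvector by the Green function at a deterministic real energy. We then count only those traps which are attached by many very light edges. Such a trap hardly perturbs the rest of the vector, and it almost always touches a vertex where the vector is not small.

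\medskip\noindent\textit{Upper bound:} Large entries correspond to Green function entries which are hyperbolically far from $\ii$. We bound a moment of the exponential of this distance by removing one vertex at a time. If the vertex has a single neighbor in the giant component, one step of the chain appears, and it contracts for $p<\kappa$. If it has two or more, then usually one of them is typical, and the recursion stops. A similar dichotomy governs small value probabilities of branching processes \cite{MO}.

\medskip\noindent\textit{Delocalization:} Both bounds need control of the resolvent at distance about $1/n$ from the real axis. A sampling argument shows that the empirical law of its diagonal entries nearly solves \eqref{rde}. We do not prove that \eqref{rde} is stable, or that its non-real solution is unique. It is enough to show that real solutions cannot be approached by non-real ones. Near a real solution, \eqref{rde} dominates a branching random walk on $\HH$, and $\Lambda>1$ makes this walk recurrent. This is a geometric version of the resonance mechanism of \cite{AW}; see \cite{BP} for recurrence of branching random walks.

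\section{Transfer matrices and traps}\label{s:chain}

\subsection{Notation and averaging}
The constants $C,c>0$ may depend on $d$, $I$ and fixed exponents, and $\asymp$ denotes equality up to such constants. We write $z=E+\ii\eta$ and $G=(Z-z)^{-1}$. The pairing $\ip\cdot\cdot$ is bilinear, and $\1_x$ is a coordinate vector. A superscript $(x)$ means that the vertex $x$ has been removed. If $b$ is the row of $x$, then
\begin{equation}\label{ident}
G_{xx}=\frac{-1}{z+\ip b{G^{(x)}b}},\qquad G_{yy}-G^{(x)}_{yy}=\frac{G_{xy}^2}{G_{xx}},\qquad \sum_y|G_{xy}|^2=\frac{\Im G_{xx}}\eta.
\end{equation}
The matrix $\Im G$ is positive semidefinite. For any real positive semidefinite matrix $P$, a top eigenvector $e$ satisfies
\begin{equation}\label{psd}
\ip b{Pb}\ge\ip be^2\max_yP_{yy}\qquad\text{for all real }b.
\end{equation}
For $g\in\HH$ let
$$\Gamma(g)=\frac{1+|g|^2}{\Im g}=2\cosh\dist(g,\ii),$$
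where $\dist$ is the hyperbolic distance, and let $\Gamma=\infty$ on $\R$. Then $\Gamma(-1/g)=\Gamma(g)$. For $M\in SL_2(\R)$ we have $\Gamma(Mg)\le\|M\|^2\Gamma(g)$ and $\Gamma(M^{\pm1}\ii)\asymp\|M\|^2$.

We will need our estimates also for networks on $n'$ vertices, $n-\log^3n\le n'\le n$, with the same edge probability $d/n$ and the same threshold $\sqrt n$ in the definition of $\cC$. The proofs apply to these without change, uniformly in $n'$.

We use the following standard facts about the graph; see \cite[Chapter 4]{vdH}. Fix $\delta>0$ and $k$. Outside an event of probability $O(n^{-2})$:
\begin{enumerate}
\item[(G1)] $\big||\cC|-(1-\rho)n\big|\le\delta n$, and all other components have at most $\log^2n$ vertices;
\item[(G2)] there are at most $dn$ edges, and all degrees are at most $\log n$;
\item[(G3)] for each rooted tree with at most $k$ vertices, the fraction of vertices whose component is that tree is within $\delta$ of its Poisson$(d)$ Galton-Watson probability.
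\end{enumerate}
The error bound comes from the exploration process, which excludes components of intermediate size, and from Bernstein's inequality for the edge exposure martingale. It follows that, outside an event of probability $O(n^{-2})$, a given vertex $x$ lies in $\cC$ if and only if it has a neighbor in $\cC^{(x)}$.

We also use the \emph{many-to-one formula}. In a Poisson Galton-Watson tree with mean $d'$, the expectation of a sum over generation $k$ is $d'^k$ times an expectation for a path of length $k$ with an independent copy of the tree rooted at each of its $k+1$ vertices.

The next two lemmas are proved in the appendix. They play the role that averaging over a diagonal potential plays in \cite{AM,SW}.

\begin{lemma}\label{smallball}
Let $b$ be a standard Gaussian vector in $\R^m$, $m\ge0$, and let $Q$ be a complex $m\times m$ matrix. If $\Re z=E\ne0$, then for all $t>0$,
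$$\P\big(|z+\ip b{Qb}|\le t\big)\le C\sqrt{m+1}\;t/|E|,$$
where $C$ is an absolute constant.
\end{lemma}

Now fix a vertex $o$ with degree $m\ge1$, and write its row as $\|b\|\theta$. Let $h_m$ be the $\chi^2_m$ density, extended by zero to the negative axis. For real $E\ne0$ outside the spectrum of $Z^{(o)}$, define
\begin{equation}\label{palmdef}
u=G^{(o)}(E)\theta,\qquad \tau=-\frac E{\ip\theta u},\qquad \varpi=\frac{\tau h_m(\tau)}{|E|},\qquad \Psi=\frac{\1_o-\sqrt\tau\,u}{\sqrt{1+\tau\|u\|^2}}.
\end{equation}
We set $\varpi=0$ if $m=0$ or $\tau\notin(0,\infty)$; in that case $\Psi$ is not needed. None of these quantities depends on $\|b\|$. Stirling's formula gives, for $E\in I$ and $0\le p<\frac12$,
\begin{equation}\label{varpi}
\varpi\,\tau^{-p}\le C\sqrt m.
\end{equation}

\begin{lemma}[Reduction to a fixed energy]\label{palm}
Almost surely, the nonzero eigenvalues of $Z$ are simple. Let $H\ge0$ be measurable. Conditionally on the graph, on $Z^{(o)}$ and on $\theta$,
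$$\E\sum_{\lambda\ne0}\psi(o)^2H(\lambda,\psi)=\int\varpi\,H(E,\Psi)\,dE,$$
where the sum is over the normalized eigenpairs with $\psi(o)>0$.
\end{lemma}

If $H$ is invariant under $\psi\mapsto-\psi$ and under permutations of the coordinates, then by exchangeability
\begin{equation}\label{palm2}
\frac1n\,\E\sum_{(\lambda,\psi)\in\cE(I)}H(\lambda,\psi)=\int_I\E\big[\varpi H(E,\Psi);\,o\in\cC\big]\,dE.
\end{equation}
Lemma \ref{palm} also gives a Wegner estimate. Given the graph, the expected number of eigenvalues that a component $S$ has in an interval $J$ is at most
\begin{equation}\label{wegner}
\frac{C|J|}{\min_{E\in J}|E|}\sum_{x\in S}\sqrt{\deg x}.
\end{equation}
So the distance $\Delta$ from $E\in I$ to the spectrum satisfies $\P(\Delta\le t/n)\le Ct$. For $\eta=1/n$ we have $\|G(E)\1_y\|^2\le(1+\eta^2/\Delta^2)\,\eta^{-1}\Im G_{yy}(E+\ii\eta)$. Together with Lemma \ref{smallball}, this shows that for a fixed vertex $y$,
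\begin{equation}\label{tight}
G_{yy}(E)\quad\text{and}\quad n^{-1}\|G(E)\1_y\|^2\quad\text{are tight, uniformly in }n\text{ and }E\in I.
\end{equation}

\subsection{The exponent}
In the rest of this section the chain has potential $V_*$. Its $j$th \emph{step} consists of $w_j$ and the copy of $\T_*$ that produces $V_j$. A weighted tree is \emph{$K$-tame} if it has at most $K$ vertices and its weights have absolute values in $[1/K,K]$. A step is $K$-tame if its tree is, and in addition $1/K\le|w_j|\le K$ and $|V_j|\le K$. We identify $g\in\R\cup\{\infty\}$ with the direction of $(g,1)$ in the projective line.

\begin{lemma}\label{align}
For $E\ne0$ there are $K$ and $c\in(0,1)$ with the following properties.
\begin{enumerate}
\item The law of $G_{vv}(E)$, restricted to the event that $\T_*$ is $K$-tame, dominates $c$ times the uniform measure on the projective line.
\item For all real $2\times2$ matrices $A$ and $B$, with probability at least $c$ the first two steps are $K$-tame and $\|AM_1M_2B\|\ge c\|A\|\|B\|$.
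\end{enumerate}
In \emph{(2)}, the constants can be chosen locally uniformly in $E$.
\end{lemma}

\begin{proof}
With positive probability, the root has exactly two children, one of which is a leaf while the other has a single child that is a leaf. Then
$$V_*=-\frac{w_1^2}E+\frac{w_2^2E}{w_3^2-E^2}.$$
This is a smooth map of $(0,\infty)^3$ onto the projective line. It is a submersion, as one sees by varying $w_1$ where $V_*$ is finite and $w_3$ where it is infinite. The projective line is compact, so (1) follows.

For (2), the singular value decomposition gives unit vectors $e,e'$ such that $\|AM_1M_2B\|\ge\|A\|\|B\|\,|\ip e{M_1M_2e'}|$. For generic values of $w_2$, the second coordinate of $M_2e'$ is nonzero as long as $E+V_2\ne0$. In that case $\ip e{M_1M_2e'}\ne0$ for all but at most one value of $V_1$. By (1), this inner product is therefore nonzero with positive probability. Fatou's lemma and compactness in $(e,e',E)$ give uniform constants.
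\end{proof}

\begin{lemma}\label{exponent}
There is a continuous function $\kappa:\R\setminus\{0\}\to(0,\frac12)$ such that $d_*\Theta_E(p)<1$ for $0\le p<\kappa(E)$, and $d_*\Theta_E(p)>1$ for $\kappa(E)<p<\frac12$. It satisfies \eqref{kappa}.
\end{lemma}

\begin{proof}
By Lemma \ref{smallball}, $\E|V_*|^s$ is locally bounded in $E$ for each $s<1$. Also
\begin{equation}\label{Mnorm}
|w|^{-1}\le\|M(a,w)\|\le|w|+(1+|a|)|w|^{-1}.
\end{equation}
Hence $a_k=\E\|M^{(k)}\|^{2p}$ is finite for $p<\frac12$. By uniform integrability, it is continuous in $(E,p)$. We have $a_{k+l}\le a_ka_l$, while Lemma \ref{align}(2) gives $a_{k+l+2}\ge c^2a_ka_l$. Therefore
$$(c^2a_k)^{1/(k+2)}\le\Theta_E(p)\le a_k^{1/k}.$$
Both bounds converge to $\Theta_E(p)$, which is thus jointly continuous. Taking $k=1$ and using \eqref{Mnorm}, we see that $\Theta_E(p)\to\infty$ as $p\uparrow\frac12$. Finally, $\log\Theta_E$ is convex and vanishes at $0$, so it crosses the level $\log(1/d_*)>0$ exactly once.
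\end{proof}

\subsection{Construction of traps}
Suppose that real numbers $g_1,\dots,g_{k+1}$ satisfy $g_j=M_jg_{j+1}$. Then $M_j(g_{j+1},1)^\top=-(w_jg_j)^{-1}(g_j,1)^\top$. So, if $e$ is the unit vector along $(g_{k+1},1)$,
\begin{equation}\label{path}
(1+g_{k+1}^2)\prod_{j=1}^k(w_jg_j)^2=\frac{1+g_1^2}{\|M^{(k)}e\|^2}.
\end{equation}

\begin{proposition}\label{trap}
Let $E\ne0$ and $p>\kappa(E)$. There is $K$ such that for all large $t$ the following holds with probability at least $t^{-1-p}$. The tree $\T_*$ has at most $K\log t$ vertices, its weights are at least $1/K$ in absolute value, and
$$|G_{vv}(E)|\le1,\qquad\|G(E)\1_v\|^2\ge t.$$
\end{proposition}

\begin{proof}
Fix $\kappa(E)<p_1<p_2<\min\{p,\frac12\}$ and a large constant $B$.

\smallskip\noindent\textbf{A path with large norm.} There exist $k_0$ and a power of two $t_0\ge1$ such that
$$d_*^{k_0}\,\P\big(t_0\le\|M^{(k_0)}\|^2<2t_0\big)\ge2Bt_0^{-p_2}.$$
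Otherwise, summing over $t_0$ would show that $d_*^k\E\|M^{(k)}\|^{2p_1}$ is bounded in $k$, contrary to Lemma \ref{exponent}. The left side is at most $1$, so $t_0\ge B$. Choose $K_1$, at least as large as the constant in Lemma \ref{align}, so that requiring all $k_0$ steps to be $K_1$-tame loses at most a factor $2$.

Concatenate $r$ such blocks, separating consecutive blocks by two steps as in Lemma \ref{align}(2). With $k=rk_0+2(r-1)$, we obtain
$$d_*^k\,\P\big(\text{all steps are $K_1$-tame},\ (c_1t_0)^r\le\|M^{(k)}\|^2\le(C_1t_0)^r\big)\ge(c_1Bt_0^{-p_2})^r,$$
where $c_1$ and $C_1$ do not depend on $B$. Fix $B$ so large that $c_1B\ge2$ and $B\ge C_1c_1^{-2-p_2}$. Let $r$ be the least integer with $(c_1t_0)^r\ge100K_1^2t$. Then $k\le C\log t$, and
\begin{equation}\label{blocks}
d_*^k\,\E\big[\|M^{(k)}\|^{-2};\ \text{all steps are $K_1$-tame},\ \|M^{(k)}\|^2\ge100K_1^2t\big]\ge ct^{-1-p_2}.
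\end{equation}

\noindent\textbf{Tuning the far end.} Form a path $x_1=v,x_2,\dots,x_{k+1}$ with weights $w_1,\dots,w_k$. Root the tree of the $j$th step at $x_j$, and root one more copy of $\T_*$ at $x_{k+1}$. Let $g_j$ be the Green function at $x_j$ of the subtree of its descendants. Then $g_j=M_jg_{j+1}$ and $|G_{vx_j}|=|g_j|\prod_{i<j}|w_ig_i|$. So the left side of \eqref{path} equals $G_{vx_{k+1}}^2+w_k^2G_{vx_k}^2$. Writing $M=M^{(k)}$, and $e'$ for the unit vector along $(g_1,1)$, we get on the event in \eqref{blocks}
$$\|G(E)\1_v\|^2\ge K_1^{-2}\|Me\|^{-2}=K_1^{-2}\|M^{-1}e'\|^2.$$
The directions $e'$ with $|g_1|\le1$ and $\|M^{-1}e'\|\ge\|M\|/10$ form a set of angular measure at least $1$. The projective action of $M^{-1}$ has derivative at least $\|M\|^{-2}$. By Lemma \ref{align}(1), with conditional probability at least $c\|M\|^{-2}$, the last tree is $K_1$-tame and $e'$ lies in this set. Then $|G_{vv}|\le1$ and $\|G(E)\1_v\|^2\ge t$.

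By \eqref{blocks} and the many-to-one formula, the expected number of vertices in generation $k$ of $\T_*$ for which all these conditions hold is at least $ct^{-1-p_2}$. A tree containing such a vertex has at most $K_1(k+1)$ vertices. Dividing by this number proves the proposition.
\end{proof}

\section{Delocalization at the optimal scale}\label{s:deloc}

The goal of this section is the following estimate and its consequences for eigenvectors.

\begin{proposition}\label{local}
For every $\delta>0$ there are $L,C,c>0$ such that for all $E\in I$ and $0<\eta\le c$,
$$\P\big(\#\{x\in\cC:\Gamma(G_{xx}(E+\ii\eta))\ge L\}>\delta n\big)\le Ce^{-c\sqrt{n\eta}}+Cn^{-2}.$$
\end{proposition}

We equip probability measures on $\overline\HH$ with the bounded Lipschitz metric. By Lemma \ref{smallball}, $\Phi_z\mu(|g|>t)\le C/t$ for all $\mu$ and all $z$ with $\Re z\in I$. The same lemma shows that $(z,\mu)\mapsto\Phi_z\mu$ is continuous. Hence
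$$\cS=\{(z,\mu):z\in I+\ii[0,1],\ \Phi_z\mu=\mu\}$$
is compact. Let $\cS^0$ be the closed subset of real solutions, and let $\cS^+=\cS\setminus\cS^0$. In subsection \ref{ss:real} we show that $\cS^+$ is closed too. In subsection \ref{ss:self} we show that the resolvent stays near $\cS$, and hence near $\cS^+$. Subsection \ref{ss:vec} passes to eigenvectors.

\subsection{Real solutions are unstable}\label{ss:real}
Let $B$ be the open hyperbolic ball of radius $1$ around $\ii$.

\begin{lemma}\label{return}
Let $\mu$ be a real solution with $\Lambda(E,\mu)>1$. For some $k$, the chain with potential $\Sigma_\mu$ satisfies $d^k\,\P(M^{(k)}g\in B)\ge4$ for all $g\in\overline B$.
\end{lemma}

\begin{proof}
The measure $\mu$ has an atom at $-1/E$. It also charges numbers of the opposite sign, namely $-1/(E-w^2/E)$ with $w^2>E^2$. Considering the event $N=1$, we see that the law of $\Sigma_\mu$ dominates a positive multiple of Lebesgue measure on each bounded interval. Write $a_j=E+V_j$.

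\smallskip\noindent\textbf{Three steps connect points at the same distance from $\ii$.} Suppose that $\Gamma(\zeta_1)\asymp\Gamma(\zeta_2)\asymp4^j$. We claim that
\begin{equation}\label{three}
\P\big(\dist(M_1M_2M_3\zeta_1,\zeta_2)\le C\big)\ge c4^{-j}.
\end{equation}
Require $w_1,w_2,w_3,|a_1|,|a_3|\in[1,2]$. Require also that $a_3$ has the sign of $\Re\zeta_1$, and that $a_1$ has the sign of $\Re(1/\zeta_2)$. Then the points
$$\zeta=M_3\zeta_1=\frac{-1}{a_3+w_3^2\zeta_1},\qquad \zeta'=\frac{-1}{M_1^{-1}\zeta_2}=\frac{w_1^2}{a_1+1/\zeta_2}$$
have modulus at most $4$. Since $M_1$ and $M_3$ are bounded, $\Im\zeta\asymp\Im\zeta'\asymp4^{-j}$. With conditional probability at least $c4^{-j}$ we have $|a_2+w_2^2\Re\zeta-\Re\zeta'|\le4^{-j}$. In that case $a_2+w_2^2\zeta$ is within bounded hyperbolic distance of $\zeta'$, and \eqref{three} follows.

\smallskip\noindent\textbf{Going out and coming back.} Let $\pi_j=\P(2^j\le\|M^{(k)}\|<2^{j+1})$. Write $M^{(2k+3)}=AM_{k+1}M_{k+2}M_{k+3}A'$. When $\|A\|$ and $\|A'\|$ lie in the same dyadic interval, apply \eqref{three} with $\zeta_1=A'\ii$ and $\zeta_2=A^{-1}\ii$. This gives
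$$\P\big(\dist(M^{(2k+3)}\ii,\ii)\le C\big)\ge c\sum_j4^{-j}\pi_j^2\ge\frac ck\big(\E\|M^{(k)}\|^{-1}-d^{-k}\big)_+^2.$$
For the last inequality, apply Cauchy-Schwarz to the terms with $2^j\le d^k$; the other terms contribute at most $d^{-k}$ to the expectation. Since $\Lambda>1$, the right side multiplied by $d^{2k}$ tends to infinity.

On the event on the left, $M^{(2k+3)}\overline B$ lies in a fixed compact subset of $\HH$. One more step takes any point $\zeta$ of this set into $B$ with probability at least $c$, because $M(a,w)\zeta=\ii$ when $w^2=1/\Im\zeta$ and $a=-w^2\Re\zeta$.
\end{proof}

\begin{lemma}\label{closed}
The set $\cS^+$ is compact.
\end{lemma}

\begin{proof}
Suppose that $(z_n,\mu_n)\in\cS^+$ converges to $(E,\mu)\in\cS^0$. Then $\beta_n:=\mu_n(\overline B)\to0$.

We first check that $\beta_n>0$ for large $n$. The support of $\mu_n$ contains $-1/z_n$ and a point $g\in\HH$. For small $w_1\ne0$, one can choose $w_2$ so that $z_n+w_1^2g-w_2^2/z_n$ has real part zero. By \eqref{rde}, the support therefore contains $\ii y$ for some $y>0$. Now take $g=\ii y$ and $w_2=|z_n|$. The same expression equals $\ii(2\Im z_n+w_1^2y)$, which is $\ii$ for a suitable $w_1$. So $\ii$ belongs to the support.

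Take $k$ from Lemma \ref{return}. Place independent $\mu_n$-distributed values on generation $k$ of a weighted Poisson$(d)$ tree, and run the recursion in \eqref{rde} up to the root. The value at the root has law $\mu_n$. For a vertex $x$ in generation $k$, consider the event that the root value is in $B$ and that $x$ is the only vertex of its generation with a value in $\overline B$. These events are disjoint. In the many-to-one formula, the expected number of vertices of generation $k$ other than $x$ with a value in $\overline B$ is $O(\beta_n)=o(1)$. Hence
$$\beta_n\ge d^k\beta_n\Big(\inf_{g\in\overline B}\P\big(M_n^{(k)}g\in B\big)-o(1)\Big),$$
where $M_n^{(k)}$ is a product of $k$ independent copies of $M(z_n+\Sigma_{\mu_n},w)$. This product converges in law to $M^{(k)}$. Since $B$ is open and $\overline B$ is compact, Lemma \ref{return} gives $\beta_n\ge2\beta_n$ for large $n$, a contradiction.
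\end{proof}

\subsection{Self-consistency in the finite network}\label{ss:self}
Let $\hat\mu_z$ be the empirical measure of the diagonal entries of $G(z)$.

\begin{lemma}\label{self}
For every $\delta>0$ there are $C,c>0$ such that for $z\in I+\ii(0,1]$, the pair $(z,\hat\mu_z)$ is within distance $\delta$ of $\cS$ with probability at least $1-Ce^{-c\sqrt{n\eta}}$.
\end{lemma}

\begin{proof}
We may assume that $n\eta$ is large. Put $r=\lceil\sqrt{n\eta}\rceil$. For $n-r\le j\le n$, let $G^{[j]}$ be the resolvent of the network on $\{1,\dots,j\}$, and let $\hat\mu^{[j]}$ be the empirical measure of its diagonal. By \eqref{ident}, removing a vertex changes the other diagonal entries by at most $1/\eta$ in total. So every $\hat\mu^{[j]}$ is within $Cr/(n\eta)$ of $\hat\mu_z$.

For a bounded Lipschitz function $\varphi$, we evaluate $r^{-1}\sum_{j>n-r}\varphi(G^{[j]}_{jj})$ in two ways. First, add the vertices in increasing order. Let $\nu_j$ be the conditional law of $G^{[j]}_{jj}$ given the network on $\{1,\dots,j-1\}$. The $j$th term then has conditional mean $\int\varphi\,d\nu_j$. Second, label the vertices by an independent uniform permutation, which does not change the law of $Z$, and reveal the labels in decreasing order. The vertex labelled $j$ is uniform among those remaining, so the $j$th term has conditional mean $\int\varphi\,d\hat\mu^{[j]}$.

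Let $\varphi_1,\varphi_2,\dots$ be Lipschitz functions that are dense in $C_c(\overline\HH)$. Apply Azuma's inequality to both martingales. For each fixed $l$ and large $n\eta$, with probability at least $1-Ce^{-cr}$,
\begin{equation}\label{azuma}
\Big|\int\varphi_i\,d\hat\mu_z-\frac1r\sum_{j>n-r}\int\varphi_i\,d\nu_j\Big|\le\frac1l\qquad\text{for all }i\le l.
\end{equation}

It remains to show that, for $l$ large enough, \eqref{azuma} and $n\eta\ge l$ force $(z,\hat\mu_z)$ to be within $\delta$ of $\cS$. If not, take a sequence of deterministic counterexamples with $l\to\infty$. The measures $\nu_j$ are uniformly tight by Lemma \ref{smallball}. So \eqref{azuma} shows that, along a subsequence, $z\to z_0$ and $\hat\mu_z$ converges to a probability measure $\mu$. All the $\hat\mu^{[j]}$ then converge to $\mu$ as well.

The vertex $j$ has an asymptotically Poisson$(d)$ number of uniformly chosen neighbors. The diagonal entries of $G^{[j-1]}$ at these neighbors are asymptotically i.i.d.\ with law $\mu$. The off-diagonal entries tend to zero in probability: if $|G^{[j-1]}_{yy}|\le K$, then by \eqref{ident} the average of $|G^{[j-1]}_{yy'}|^2$ over $y'$ is at most $CK/(n\eta)$. Hence $\nu_j\to\Phi_{z_0}\mu$ uniformly in $j$. Now \eqref{azuma} gives $(z_0,\mu)\in\cS$, a contradiction.
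\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
For $(z,\mu)\in\cS^+$, the number $\beta=\mu(\HH)$ is positive and satisfies $\beta\ge1-e^{-d\beta}$. So $\beta\ge1-\rho$. By Lemma \ref{closed}, there is $L$ such that
\begin{equation}\label{nbhd}
\mu(\Gamma<L)>1-\rho-\delta
\end{equation}
for all $(z,\mu)$ in a neighborhood of $\cS^+$. Also, $\cS^0$ and $\cS^+$ are at positive distance from each other.

Fix small $\delta',\vartheta>0$. Apply Lemma \ref{self} with accuracy $\delta'$ at all the points $z_j=E+\ii\eta(1+\vartheta)^j$, $j\ge0$, whose imaginary part is at most $1$. The failure probabilities add up to at most $Ce^{-c\sqrt{n\eta}}$. The spectral theorem gives
$$|G_{xx}(z_{j+1})-G_{xx}(z_j)|\le\vartheta\Im G_{xx}(z_j).$$
Since $\cS$ is compact, consecutive pairs $(z_j,\hat\mu_{z_j})$ are therefore as close as we wish, if $\delta'$ and $\vartheta$ are small. The last $z_j$ has imaginary part at least $\frac12$, so the last pair is near $\cS^+$. Hence all the pairs are near $\cS^+$, and $\hat\mu_z$ satisfies \eqref{nbhd}.

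It remains to discard the vertices outside $\cC$. By (G1) and (G3), for $k$ large, at most $\delta n$ of them lie in components with more than $k$ vertices. If $\Gamma(G_{xx})<L$, then the component of $x$ has an eigenvalue within $\sqrt{L\eta}$ of $E$. Given the graph, these events are independent for different components. By \eqref{wegner}, they have probability at most $C_k\sqrt{L\eta}$ for components of size at most $k$. So for small $\eta$, Hoeffding's inequality shows that at most $\delta n$ vertices in such components have $\Gamma(G_{xx})<L$, except with probability $e^{-cn}$. Combining this with \eqref{nbhd} and (G1), at most $4\delta n$ vertices of $\cC$ have $\Gamma(G_{xx})\ge L$.
\end{proof}

\subsection{From the resolvent to eigenvectors}\label{ss:vec}

\begin{lemma}\label{transfer}
Let $0<p<\frac12$. For $E\in I$, $t,\eta>0$ and a fixed vertex $y\ne o$, put $\Gamma_y=\Gamma(G^{(o)}_{yy}(E+\ii\eta))$. Then
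$$\E\big[\varpi\min\{1,(\Psi(o)^2/t)^p\};\,o\in\cC\big]\le C\,\E\big[\min\{1,(\eta\Gamma_y/t)^p\};\,y\in\cC^{(o)}\big]+\frac Cn.$$
\end{lemma}

\begin{proof}
Condition on $Z^{(o)}$ and on the neighbors of $o$, and let $y$ be any of these neighbors. By the spectral theorem and \eqref{psd}, there is a unit vector $e\in\R^m$, not depending on $\theta$, such that
$$\Psi(o)^{-2}\ge\tau\|u\|^2\ge\frac\tau\eta\ip\theta{\Im G^{(o)}(E+\ii\eta)\theta}\ge\frac{\tau\ip\theta e^2}{\eta\Gamma_y}.$$
Since $\theta$ is uniform on the sphere, $\E|\ip\theta e|^{-2p}\le C\sqrt m$. By \eqref{varpi}, the conditional expectation is at most $Cm\min\{1,(\eta\Gamma_y/t)^p\}$. Now sum over the neighbors $y\in\cC^{(o)}$ and average. The event that $o\in\cC$ has no such neighbor contributes $O(1/n)$.
\end{proof}

Take $p=\frac14$, $t=L/n$ and $\eta=K/n$ in this lemma, and apply Proposition \ref{local}. Let $n\to\infty$, then $L\to\infty$, then $K\to\infty$, and finally $\delta\to0$. This gives
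\begin{equation}\label{spread}
\lim_{L\to\infty}\limsup_{n\to\infty}\sup_{E\in I}\E\big[\varpi;\,o\in\cC,\ \Psi(o)^2>L/n\big]=0.
\end{equation}
Let $H_L(\psi)=\sum_x\psi(x)^2\1\{\psi(x)^2>L/n\}$. By Lemma \ref{palm}, we obtain
\begin{equation}\label{ergodic}
\lim_{L\to\infty}\limsup_{n\to\infty}\frac1n\,\E\sum_{(\lambda,\psi)\in\cE(I)}H_L(\psi)=0.
\end{equation}

\section{Large entries: lower bound}\label{s:lower}

Recall the quantities \eqref{palmdef}. Let $\cA_L$ be the event that $o\in\cC$ and
$$m\le L,\qquad L^{-1}\le\tau\le L,\qquad\|u\|^2\le Ln,\qquad\#\{y:|u_y|\ge1/L\}\ge n/L.$$

\begin{lemma}\label{typical}
For large $n$ and all $E\in I$, we have $\E[\varpi;\,o\in\cC]\ge c$. Moreover,
$$\lim_{L\to\infty}\limsup_{n\to\infty}\ \operatorname*{ess\,sup}_{E\in I}\ \E\big[\varpi;\,o\in\cC,\ \cA_L^c\big]=0.$$
\end{lemma}

\begin{proof}
By \eqref{tight}, (G1) and (G3), for $K$ large the following has probability at least $c$. The vertex $o$ has exactly two neighbors, one isolated in $Z^{(o)}$ and the other a vertex $y\in\cC^{(o)}$ with $|G^{(o)}_{yy}(E)|\le K$. If also $|\theta_y|$ is below a small constant, then $\ip\theta u$ is close to $-1/E$. So $\tau$ is close to $E^2$, and $\varpi\ge c$.

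For the second claim, we call an event small if it has small measure under $\varpi\1\{o\in\cC\}\,d\P$. Since $\varpi\le C\sqrt m$, the event that $m$ is large is small. For bounded $m$, the weight $\varpi$ tends to zero as $\tau\to0$ or $\tau\to\infty$. By \eqref{tight}, $\|u\|^2/n$ is tight. This deals with the first three conditions.

For almost every $E$,
$$\E\big[\varpi H_{L_0}(\Psi);\,o\in\cC\big]=\E\big[\varpi;\,o\in\cC,\ \Psi(o)^2>L_0/n\big],$$
because by Lemma \ref{palm} and \eqref{palm2} the two sides have the same integral over every interval. So by \eqref{spread}, for $L_0$ large, outside a small event we have both $\Psi(o)^2\le L_0/n$ and $H_{L_0}(\Psi)\le\frac12$. The entries with $\frac1{4n}\le\Psi(y)^2\le L_0/n$ then carry mass at least $\frac14$, so there are at least $n/(4L_0)$ of them. Each of them, other than $o$, has $u_y^2=\Psi(y)^2/(\tau\Psi(o)^2)\ge1/(4L_0\tau)$.
\end{proof}

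In particular, \eqref{palm2} and \eqref{varpi} give $\E|\cE(I)|\asymp n$.

\begin{proposition}\label{lower}
Let $p>\max_I\kappa$ and $\alpha\in(0,1)$. Put $f=\alpha-p(1-\alpha)$ and $N_\alpha(\psi)=\#\{x:\psi(x)^2\ge n^{-\alpha}\}$.
\begin{enumerate}
\item If $f>0$, then $N_\alpha(\psi)\ge n^f$ for almost all pairs in $\cE(I)$.
\item For either sign of $f$, we have $\E\sum_{\cE(I)}N_\alpha(\psi)\ge n^{1+f}$ for large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $E\in I$ and integers $L$ and $\ell$. Put $t=n^{1-\alpha}\log^8n$. Call an edge \emph{light} if its weight is at most $1/\log n$ in absolute value. Let $\cT$ be the set of weighted trees $T$, with root $v$, which have at most $\log^2n$ vertices and no light edge, and whose Green function satisfies
$$|G^T_{vv}(E)|\le1,\qquad\|G^T(E)\1_v\|^2\ge t.$$
A vertex set $S\not\ni o$ is a \emph{trap} if it spans a tree in $\cT$ and exactly $\ell$ edges leave it, all of which are light, start at the root, and avoid $o$. A trap is a connected component of the graph of edges that are not light. So distinct traps are disjoint.

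\smallskip\noindent\textbf{Counting traps.} Let $N$ be the number of traps. The Poisson$(d)$ tree conditioned to be finite is $\T_*$, and traps have at most $\log^2n$ vertices. Hence
$$\bar N:=\E N=(1+o(1))\,n\,\rho\,\P(\T_*\in\cT)\,\frac{\big(d\,\P(|w|\le1/\log n)\big)^\ell}{\ell!}.$$
Applying Proposition \ref{trap} with an exponent strictly between $\kappa(E)$ and $p$, we get
\begin{equation}\label{Nbar}
\bar N/n^f\to\infty.
\end{equation}
The events that two disjoint sets are traps depend on each other only through the pairs of vertices between the sets. Requiring the absence of these edges once, and not twice, changes the probability by a factor $1+O(n^{-1}\log^4n)$. The only edge allowed is a light one between the two roots, and this case has relative weight $O(n^{-1}\log n)$. So $\E N(N-1)\le(1+o(1))\bar N^2$. If $f>0$, it follows that $N/\bar N\to1$ in probability.

\smallskip\noindent\textbf{Planting a trap.} The expectation of a sum over traps equals $\bar N$ times an expectation under the following law $\hat\P$. First a set $S$ and a tree $T\in\cT$ on it are chosen. The other vertices carry an independent Gaussian network. The root $v$ is joined to $\ell$ uniformly chosen vertices outside $S\cup\{o\}$, with independent Gaussian weights conditioned to be light. Let $b$ be the vector of these weights.

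We mark by a prime the quantities \eqref{palmdef}, and the event $\cA_L$, for the network without $S$. Let $G'$ be the Green function at $E$ of the network without $S\cup\{o\}$. Solving $(Z^{(o)}-E)u=\theta$ in block form gives
\begin{equation}\label{block}
u|_S=-\xi\,G^T\1_v,\qquad u|_{S^c}=u'+\xi\,G^T_{vv}\,G'b,\qquad \xi=\frac{\ip b{u'}}{1-G^T_{vv}\ip b{G'b}}.
\end{equation}
The support of $b$ is uniformly random. So by \eqref{tight}, the quantities $\ip b{u'}$, $\ip b{G'b}$ and $n^{-1/2}\|G'b\|$ tend to zero in $\hat\P$-probability, uniformly in $T$. Since $|G^T_{vv}|\le1$, we have, in probability,
\begin{equation}\label{perturb}
\xi=(1+o(1))\ip b{u'},\qquad\|u|_{S^c}-u'\|=o(\sqrt n),\qquad\ip\theta u=\ip\theta{u'}+o(1).
\end{equation}

Call a trap \emph{good} if $\|u|_S\|^2\ge\frac14n^{1-\alpha}\log^4n$. Let $\cB$ be the event that at least $n/(2L)$ vertices have $|u'_y|\ge1/(2L)$. This event does not depend on $b$. Given $\cB$, the root is joined to one of these vertices with probability at least $1-e^{-\ell/(2L)}$. The weight of that edge has density $O(\log n)$, so $|\ip b{u'}|\ge\log^{-2}n$ with conditional probability $1-o(1)$. By \eqref{block} and \eqref{perturb}, for every event $\cB'\subset\cB$ determined by the network without $S$,
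\begin{equation}\label{good}
\hat\P(\cB',\ S\text{ is not good})\le e^{-\ell/(2L)}\,\hat\P(\cB')+o(1).
\end{equation}
Finally, suppose that $\tau\ge1/(2L)$ and $\|u|_{S^c}\|^2\le2Ln$. Then for large $n$ a good trap $S$ contains a vertex $x$ with
\begin{equation}\label{peak}
\Psi(x)^2\ge\frac{\|u|_S\|^2/\log^2n}{2L+2Ln+\|u|_S\|^2}\ge n^{-\alpha}.
\end{equation}

\noindent\textbf{Proof of (1).} By \eqref{perturb}, $\hat\P(\cA_L\setminus\cB)\to0$. So by \eqref{good}, the expected number of traps that are not good, on the event $\cA_L$, is at most $(e^{-\ell/(2L)}+o(1))\bar N$. Use Markov's inequality and $N/\bar N\to1$. Then \eqref{Nbar} and \eqref{peak} give
$$\limsup_{n\to\infty}\P\big(\cA_L,\ N_\alpha(\Psi)<n^f\big)\le2e^{-\ell/(2L)}.$$
The left side does not depend on $\ell$, so it is zero. On $\cA_L$ we have $\varpi\le C\sqrt L$. Now apply \eqref{palm2}, dominated convergence in $E$, and Lemma \ref{typical} with $L\to\infty$.

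\smallskip\noindent\textbf{Proof of (2).} By Lemma \ref{typical}, we can fix $L$ so that $\hat\P(\cA_L')\ge c$ for large $n$ and almost every $E\in I$. Take $\ell=2L$. Since $\cA_L'\subset\cB$, \eqref{good} shows that with $\hat\P$-probability at least $c'>0$, the event $\cA_L'$ occurs and $S$ is good. By \eqref{perturb}, we may assume in addition that $\tau\in[\frac1{2L},2L]$ and $\|u|_{S^c}\|^2\le2Ln$. Then $o\in\cC$, $\varpi\ge c$, and \eqref{peak} applies. Summing over the disjoint traps,
$$\E\big[\varpi N_\alpha(\Psi);\,o\in\cC\big]\ge c\bar N.$$
The claim follows from \eqref{palm2}, \eqref{Nbar} and Fatou's lemma.
\end{proof}

\section{Large entries: upper bound}\label{s:upper}

Throughout this section, $\eta=n^{-1}\log^4n$. In subsection \ref{ss:mom} we upgrade Proposition \ref{local} to a moment bound with the optimal exponent. In subsection \ref{ss:proofs} we deduce the main theorems.

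\subsection{Moments of the distance to the boundary}\label{ss:mom}

\begin{proposition}\label{moment}
Let $0<p<\kappa_I$. For the networks on $n$ and on $n-1$ vertices,
$$\sup_{E\in I}\E\big[\Gamma(G_{xx}(E+\ii\eta))^p;\,x\in\cC\big]\le C.$$
\end{proposition}

\begin{proof}
By compactness, it suffices to treat energies $E\in I$ near a fixed $E_0\in I$.

\smallskip\noindent\textbf{A Lyapunov function.} Use the chain with potential $V_*$ at $E_0$. For $y\in\mathbb C^2$, define
$$\cN(y)=\sum_{k\ge0}d_*^k\,\E\|M^{(k)}y\|^{2p}.$$
By Lemma \ref{exponent}, the series converges uniformly on the unit sphere. So $\cN$ is continuous and homogeneous, and $\cN(y)\asymp\|y\|^{2p}$. For some $\gamma>0$,
\begin{equation}\label{lyap}
d_*\,\E\,\cN(M_1y)=\cN(y)-\|y\|^{2p}\le(1-4\gamma)\,\cN(y).
\end{equation}
Put $\phi(g)=\cN(g,1)/(\Im g)^p$, so that $\phi\asymp\Gamma^p$. Let $\Im a\ge0$ and $(y_1,y_2)^\top=M(a,w)(g,1)^\top$. Then $\Im(y_1\bar y_2)\ge\Im g$, and so
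\begin{equation}\label{phi}
\phi\Big(\frac{-1}{a+w^2g}\Big)\le\frac{\cN(y_1,y_2)}{(\Im g)^p}.
\end{equation}
For the network on $n-j$ vertices, $j\le2\log^2n$, and for a large constant $K$, define
$$A_j=\E\big[\phi(G_{xx});\,x\in\cC\big],\qquad A_j'=\E\big[\phi(G_{xx});\,x\in\cC,\ |G_{xx}|>K\big].$$

\noindent\textbf{Negligible events.} By \eqref{ident} and the Cauchy-Schwarz inequality,
$$\Gamma(G_{xx})\le\eta^{-1}\Big(1+|z|^2+\sum_yZ_{xy}^2\Big).$$
Hence $A_j\le n$ for large $n$. Since $2p<1$, it also follows that an event of probability $O(n^{-1}\log^2n)$ contributes $o(1)$ to $A_j$ and $A_j'$.

Write $G'=G^{(x)}$ and $\cC'=\cC^{(x)}$. Let $\cF$ be generated by the graph without $x$ and by the weights inside $\cC'$. We may assume the $\cF$-measurable event that (G1)--(G3) hold without $x$, and that at most $\delta n$ vertices of $\cC'$ have $\Gamma(G'_{yy})\ge L$. Here $\delta$ will be chosen below, and $L$ is given by Proposition \ref{local}. We may also assume that $x\in\cC$ only if $x$ has a neighbor in $\cC'$, and that no two neighbors of $x$ lie in the same component outside $\cC'$.

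Let $m$ now denote the number of neighbors of $x$ in $\cC'$, let $b$ be the vector of their weights, and let $Q$ be the restriction of $G'$ to them. Then
$$G_{xx}=-\frac1{z+V+\ip b{Qb}},\qquad V=\sum_{y\notin\cC'}Z_{xy}^2G'_{yy}.$$
Given $\cF$, the variable $V$ is independent of $(m,b,Q)$. The weights outside $\cC'$ have not been exposed. So Lemma \ref{smallball} and (G2) give $\E[|V|^s\mid\cF]\le C_s$ for every $s<1$. For a function $h$, write $\langle h\rangle=n^{-1}\sum_{y\in\cC'}h(G'_{yy})$.

\smallskip\noindent\textbf{One neighbor in the giant component.} A given $y\in\cC'$ is the only such neighbor with probability $\frac dn(1-\frac dn)^{|\cC'|-1}$. By (G1), $n$ times this number is close to $de^{-d(1-\rho)}=d_*$. By (G1) and (G3), the conditional law of $z+V$ is as close as we wish to the law of $E_0+V_*$, if the accuracy in these properties is high enough, $n$ is large and $E$ is close to $E_0$.

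The moment bound on $V$ and \eqref{Mnorm} give uniform integrability, and the unit sphere of $\mathbb C^2$ is compact. So \eqref{lyap} persists, with $3\gamma$ in place of $4\gamma$. By \eqref{phi},
\begin{equation}\label{one}
\E\big[\phi(G_{xx});\,m=1\mid\cF\big]\le(1-3\gamma)\langle\phi\rangle.
\end{equation}

\noindent\textbf{At least two neighbors.} We have $\Gamma(G_{xx})=\Gamma(z+V+\ip b{Qb})$. Bound the imaginary part from below by \eqref{psd}, and average over $b$ and $V$. Since $2p<1$, the result is at most $Cm^2R^p$, where
$$R=\frac{1+\max_{y,y'}|Q_{yy'}|^2}{\max_y\Im Q_{yy}}.$$
Write $\Gamma_y=\Gamma(Q_{yy})$, and let $y_1,y_2$ be two of the neighbors, chosen at random. Splitting the numerator according to which entry of $Q$ is largest,
$$R\le(1+K^2)\min\{\Gamma_{y_1},\Gamma_{y_2}\}+\sum_y\Gamma_y\1\{|Q_{yy}|>K\}+\sum_{y\ne y'}\frac{|Q_{yy'}|^2}{\Im Q_{yy}}.$$
Take $p$th powers, and average over the neighbors, which are uniform in $\cC'$. For the first term, use $\min\{\Gamma_{y_1},\Gamma_{y_2}\}^p\le L^p+\Gamma_{y_1}^p\1\{\Gamma_{y_2}\ge L\}$. By \eqref{ident} and Jensen's inequality, each summand of the last term contributes at most $C(n\eta)^{-p}$. The moments of $m$ are bounded, so
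\begin{equation}\label{two}
\E\big[\phi(G_{xx});\,m\ge2\mid\cF\big]\le CKL^p+CK\delta\langle\phi\rangle+C\big\langle\phi\,\1\{|\cdot|>K\}\big\rangle,
\end{equation}
where $C$ does not depend on $K$, $\delta$ or $L$.

\smallskip\noindent\textbf{Large diagonal entries.} Condition now on $Z^{(x)}$ and on all the neighbors of $x$, and let $b$ be the full row of $x$. If $|G_{xx}|>K\ge1$, then by \eqref{psd}, for any neighbor $y$,
$$\Gamma(G_{xx})\le\frac2{\ip b{\Im G'b}}\le\frac{2\,\Gamma(G'_{yy})}{\ip be^2}.$$
By Lemma \ref{smallball}, the event $|G_{xx}|>K$ has conditional probability at most $C\sqrt{\deg x}/K$. The variable $|\ip be|^{-2p}$ has a finite moment of some order greater than $1$. Apply H\"older's inequality, and sum over the neighbors $y\in\cC'$. This gives
\begin{equation}\label{large}
A_j'\le CK^{-c}A_{j+1}+o(1).
\end{equation}

\noindent\textbf{Finishing the proof.} Combining \eqref{one}, \eqref{two} and \eqref{large},
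$$A_j\le(1-3\gamma+CK\delta)A_{j+1}+CK^{-c}A_{j+2}+CKL^p.$$
Choose $K$ so that $CK^{-c}\le\gamma$, and then $\delta$ so that $CK\delta\le\gamma$. We obtain $A_j\le(1-\gamma)\max\{A_{j+1},A_{j+2}\}+C$. Iterating up to $j\approx\log^2n$, where $A_j\le n$, shows that $A_0$ and $A_1$ are bounded.
\end{proof}

Insert this bound into Lemma \ref{transfer} with $t=1$, and use Lemma \ref{palm}. For every $0<p<\kappa_I$ we obtain
\begin{equation}\label{upper}
\frac1n\,\E\sum_{(\lambda,\psi)\in\cE(I)}\sum_x|\psi(x)|^{2+2p}\le C\Big(\frac{\log^4n}n\Big)^p.
\end{equation}

\subsection{Proofs of Theorems \ref{main1} and \ref{main2}}\label{ss:proofs}
Write $S_q=\sum_x|\psi(x)|^{2q}$. Then $S_1=1$, and $\log S_q$ is convex in $q$. By Jensen's inequality, $S_q\ge n^{1-q}$ for $q\ge1$, and $S_q\le n^{1-q}$ for $q\le1$.

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\e'>0$ be small compared with $\e$. Since $\kappa$ is continuous, we may subdivide $I$ and assume that $0<p<\kappa(E)<p'<p+\e'$ throughout $I$. By \eqref{upper} and Markov's inequality, almost all pairs satisfy $S_{1+p}\le n^{-p+\e'}$.

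This gives the upper bounds in \eqref{m2} and \eqref{m3}, because $\|\psi\|_\infty^{2+2p}\le S_{1+p}$ and $N_\alpha(\psi)\le n^{\alpha(1+p)}S_{1+p}$. The lower bound in \eqref{m3} is Proposition \ref{lower}(1) with exponent $p'$. The same proposition with $\alpha=\frac{p'}{1+p'}+\e'$ gives the lower bound in \eqref{m2}.

It remains to prove \eqref{m1}. For $q\le1$, convexity gives $S_q\ge S_{1+p}^{-(1-q)/p}$. For $1\le q\le1+p$, it gives $S_q\le S_{1+p}^{(q-1)/p}$. In both cases this matches the bound from Jensen's inequality. For $q\ge1+p$, we have
$$\max\{n^{1-q},\|\psi\|_\infty^{2q}\}\le S_q\le S_{1+p}^{q/(1+p)}.$$
These bounds yield \eqref{m1} when $\e'$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The upper bound in \eqref{m4} follows from \eqref{upper} with $p\uparrow\kappa_I$. For the lower bound, apply Proposition \ref{lower}(2) to a short subinterval containing a minimizer of $\kappa$.

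Consider \eqref{m5}. For $q\le1$, it follows from $S_q\le n^{1-q}$, from \eqref{m1}, and from $\E|\cE(I)|\asymp n$. For $q>1$, the upper bound follows from \eqref{upper}, since $S_q\le S_{1+p}$ for every $p<\min\{q-1,\kappa_I\}$. For the lower bound, use $S_q\ge n^{1-q}$, and also $S_q\ge n^{-q\alpha}N_\alpha(\psi)$ together with \eqref{m4} as $\alpha\downarrow0$.
\end{proof}

\appendix

\section{Key estimates}

\begin{proof}[Proof of Lemma \ref{smallball}]
We may assume that $t\le|E|/2$ and $m\ge1$. Write $b=\|b\|\theta$ and $a=\Re\ip\theta{Q\theta}$. The event implies $|E+\|b\|^2a|\le t$. Given $\theta$, this confines $\log\|b\|^2$ to an interval of length at most $3t/|E|$. The density of $\log\|b\|^2$ is at most $\sup_ss\,h_m(s)\le C\sqrt m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{palm}]
Suppose that $\lambda\ne0$ has an eigenvector with $\psi(o)=1$, and let $\psi'$ be its restriction to the other vertices. Then
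$$(Z^{(o)}-\lambda)\psi'=-\|b\|\theta,\qquad\lambda=\|b\|\ip\theta{\psi'}.$$
If $\lambda$ is an eigenvalue of $Z^{(o)}$, the first equation forces $\theta$ to be orthogonal to its eigenspace, and the second then determines $\|b\|$. So almost surely this does not happen, for any choice of $o$. A multiple eigenvalue of $Z$ is an eigenvalue of every $Z^{(o)}$ by interlacing. Hence the nonzero eigenvalues are simple.

A number $E\ne0$ outside the spectrum of $Z^{(o)}$ is an eigenvalue of $Z$ exactly when $\|b\|^2=\tau(E)$, and the eigenvector is then $\Psi$. The derivative of $\ip\theta u$ in $E$ is $\|u\|^2$. Therefore
$$\frac{d\tau}{dE}=\frac\tau E\big(1+\tau\|u\|^2\big)=\frac{\tau}{E\,\Psi(o)^2}.$$
Integrate over $\|b\|^2$, which has density $h_m$, and change variables from $\tau$ to $E$ on each interval of monotonicity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{phase}]
(1) Let $\mu$ be a real solution with $\Lambda(E,\mu)\le1$, and let $g\sim\mu$. Take $k=1$ in the supremum defining $\Lambda$. By \eqref{Mnorm} and \eqref{rde}, we get $d\,\E\min\{1,|g|\}\le K$ for an absolute constant $K\ge1$.

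With probability at least $e^{-K}$, no term of $\Sigma_\mu$ has $|g_i|>1$. The terms with $|g_i|\le1$ are independent of this event, and the sum of their absolute values has mean at most $K$. So $\P(|\Sigma_\mu|\le2K)\ge e^{-K}/2$. Using \eqref{rde} again,
$$K\ge d\,\E\min\{1,|g|\}\ge\frac{d\,e^{-K}}{2(|E|+2K)}.$$
This is impossible if $|E|\le c_0d$ and $d\ge d_0$.

For fixed $p<\frac12$, Lemma \ref{smallball} and \eqref{Mnorm} give
$$\Theta_E(p)\le\E\|M_1\|^{2p}\le C_p(1+|E|+|E|^{-1}),$$
with $C_p$ independent of $d$. Since $d_*\le d\,e^{1-d}$, we get $\kappa(E)>p$ for all large $d$ and all $d^{-1}\le|E|\le d$.

\smallskip
(2) By Kolmogorov's extension theorem, we can attach to the vertices of the tree real values $g_x$, each with law $\mu$, which satisfy the recursion in \eqref{rde}. Set $\phi(v)=g_v$. For a child $x$ of $x'$, joined to it by an edge of weight $w$, set $\phi(x)=-wg_x\phi(x')$. Then $(A-E)\phi=\1_v$.

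For $x$ in generation $k$, \eqref{path} gives $|\phi(x)|\le(1+g_v^2)^{1/2}\|M^{(k)}e\|^{-1}$. Here the product is taken along the path to $x$, and $e$ is the unit vector along $(g_x,1)$. By the many-to-one formula, it suffices to show that $\sum_kd^k\E\|M^{(k)}e\|^{-s}<\infty$ for some $s<1$, where $e$ is independent of the chain.

Write $M^{(k)}=P\operatorname{diag}(w_k,1/w_k)$, where $P$ is independent of $w_k$. For a unit vector $e'$ depending only on $P$,
$$\|M^{(k)}e\|\ge\|P\|\,|e_1'e_1w_k+e_2'e_2/w_k|.$$
Factoring the quadratic polynomial shows that $\E|aw+a'/w|^{-s}\le C\max\{|a|,|a'|\}^{-s}$ for real $a,a'$ and standard Gaussian $w$. Also, $\min\{|e_1|,|e_2|\}^{-1}\le1+|g_x|+|g_x|^{-1}$, and this has a finite $s$th moment by Lemma \ref{smallball} and \eqref{rde}. Hence
$$\E\|M^{(k)}e\|^{-s}\le C\,\E\|P\|^{-s}\le C\,\E\|M^{(k)}\|^{-s}\le C\big(\Lambda(E,\mu)/d\big)^{sk}.$$
Since $\Lambda<1$, we have $d^{1-s}\Lambda^s<1$ for $s$ close to $1$, and the series converges.
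\end{proof}

\end{document}
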